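\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\K}{\mathbb K}

\begin{document}

\title{Transitivity degrees of infinite groups\\ and Dehn filling of permutation actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The transitivity degree of a group is the supremum of all $k$ such that the group has a faithful $k$-transitive action. We show that every positive integer is the transitivity degree of a finitely generated infinite simple group. This answers a question of Hull and Osin, who asked whether an infinite group can have finite transitivity degree greater than $3$. More generally, we construct $2$-generated simple groups whose $2$-transitive actions form a countable list with arbitrarily prescribed degrees of transitivity. In particular, a group can be $k$-transitive for every $k$ without being highly transitive. Our main tool is a Dehn filling theorem for permutation actions, proved by means of very rotating families.
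\end{abstract}

\tableofcontents

\section{Introduction}

An action of a group on a set with at least $k$ points is \emph{$k$-transitive} if it is transitive on $k$-tuples of distinct points. It is \emph{highly transitive} if it is $k$-transitive for all $k$. For finite groups this is a very restrictive condition: by the classification of finite simple groups, the only $6$-transitive ones are symmetric and alternating. Infinite permutation groups are more flexible. For instance, the automorphism group of the generic $(k+1)$-uniform hypergraph is $k$-transitive but not $(k+1)$-transitive on vertices.

Such examples say little about the underlying abstract group, which usually has many unrelated actions. To obtain an invariant, Hull and Osin \cite{HO} defined the \emph{transitivity degree} $\td(G)$ as the supremum of all $k$ such that $G$ has a faithful $k$-transitive action. The values $1$, $2$, $3$ and $\infty$ occur for infinite groups, and they asked whether any other value does. The difficulty is that two opposite requirements must be met. The group must be flexible enough to have one $k$-transitive action, and rigid enough to have no better one. The usual flexible constructions produce groups that resemble free products, and these tend to be highly transitive.

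The goal of this paper is to show that there are no restrictions at all. In fact, we prescribe the whole list of $2$-transitive actions of the group. To do so we build the group and its actions together, as a limit of hyperbolic groups acting on sets with quasiconvex point stabilizers. Two kinds of steps alternate. The first improves transitivity. The second forces a subgroup without finite orbits to become the whole group, so that in the limit no unwanted maximal subgroup is left to serve as a point stabilizer.

Both steps rely on Dehn filling along hyperbolically embedded subgroups, in the geometric form developed by Dahmani, Guirardel and Osin \cite{DGO}. In that form the kernel of a filling is generated by a very rotating family, and the quotient map of spaces is a local isometry away from the apices. We use this to show that a filling transverse to an action creates no new fixed points. A bound on the number of fixed points therefore survives all steps, and this bound keeps transitivity from exceeding the prescribed level.

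Section 2 states the results and discusses earlier work. Section 3 collects the facts we quote. Section 4 studies actions with quasiconvex stabilizers, and Section 5 proves the filling theorem for such actions. The groups are constructed in Section 6, and their actions are classified in Section 7. Section 8 lists some open questions.

\section{Main results}

\subsection{Groups with prescribed multiply transitive actions}

A group is called \emph{highly transitive} if it has a faithful highly transitive action. Free non-abelian groups have this property \cite{McD,Dix}. So do non-elementary hyperbolic groups without non-trivial finite normal subgroups \cite{Cha} and, more generally, countable acylindrically hyperbolic groups without such subgroups \cite{HO}. Many groups acting on trees are also highly transitive \cite{FLMS}. In the other direction, Le Boudec and Matte Bon \cite{LM1} proved the bound $\td(G)\le 3$ for large classes of groups acting on the circle or on a tree. Hull and Osin showed that in several natural classes the transitivity degree of an infinite group is either $1$ or $\infty$, and posed the following problem.

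\begin{prob}[{\cite{HO}}]\label{p1}
Does there exist an infinite group $G$ with $3<\td(G)<\infty$?
\end{prob}

Their definition also raises a second question.

\begin{prob}\label{p2}
Is every countable group $G$ with $\td(G)=\infty$ highly transitive?
\end{prob}

To the best of our knowledge, both questions have remained open. Our main theorem settles them. We use ``$\infty$-transitive'' as a synonym for ``highly transitive''.

\begin{thm}[Theorems \ref{limit} and \ref{class}]\label{main}
Let $J$ be a countable, possibly finite or empty, set and let $k_j\in\{2,3,\ldots,\infty\}$ for $j\in J$. Then there exist a $2$-generated torsion free infinite simple group $G$ and infinite $G$-sets $X_j$, $j\in J$, such that the following hold.
\begin{enumerate}
\item[(a)] The action on $X_j$ is $k_j$-transitive. If $k_j<\infty$, it is not $(k_j+1)$-transitive.
\item[(b)] Every $2$-transitive action of $G$ is isomorphic to the action on $X_j$ for exactly one $j\in J$.
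\end{enumerate}
Moreover, every non-cyclic torsion free hyperbolic group has $2^{\aleph_0}$ pairwise non-isomorphic quotients $G$ with these properties.
\end{thm}

The theorem comes from a description of subgroups: every proper subgroup of $G$ is cyclic or has a finite orbit in some $X_j$. For $J=\emptyset$ we recover the torsion free Tarski monsters obtained by Olshanskii \cite{Ols} as quotients of hyperbolic groups, and our limit procedure is modelled on his. The description also yields all primitive actions of $G$ (Proposition \ref{max}).

\subsection{Dehn filling of actions}

Let $G$ be a hyperbolic group. We call a $G$-set \emph{quasiconvex} if it has finitely many orbits and all point stabilizers are quasiconvex in $G$. Here is the main technical result in the case of a single peripheral subgroup.

\begin{thm}[Theorem \ref{fill}]
Let $G$ be a torsion free hyperbolic group, $X$ a quasiconvex $G$-set, and $F$ a malnormal quasiconvex subgroup of $G$ that acts freely on $X$. Suppose that $N_1\lhd F$ avoids a certain finite set of non-trivial elements and that $F/N_1$ is torsion free and hyperbolic. Let $N$ be the normal closure of $N_1$ in $G$. Then $G/N$ is torsion free and hyperbolic, and $X/N$ is a quasiconvex $G/N$-set. If $h\in G\setminus\{1\}$ fixes a point of $X$, then every fixed point of $hN$ in $X/N$ is the image of a fixed point of $h$.
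\end{thm}

This statement has close relatives. Agol, Groves and Manning \cite{AGM} studied quasiconvexity and height of subgroups under Dehn filling. Minasyan \cite{Min} constructed small cancellation quotients of hyperbolic groups that preserve a given quasiconvex subset, together with conjugacy and centralizers of its elements. His theorem is the closest predecessor of Proposition \ref{absorb}. Improving transitivity by adjoining a free generator is also a known idea; see \cite{Cam} for free groups whose elements have boundedly many fixed points, and \cite{RST} for sharply $2$-transitive groups. What is new here is that the two techniques can be run together under a fixed bound on the number of fixed points, and that this determines all multiply transitive actions of the limit.

\subsection{Applications}

The following corollaries are proved in Section 7. The first answers Problem \ref{p1} positively and the second answers Problem \ref{p2} negatively.

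\begin{cor}\label{c1}
For every $k\in\{1,2,\ldots,\infty\}$, there are $2^{\aleph_0}$ pairwise non-isomorphic $2$-generated infinite simple groups $G$ with Kazhdan's property (T) and $\td(G)=k$.
\end{cor}

\begin{cor}\label{c2}
There exists a $2$-generated simple group that has a faithful $k$-transitive action for every finite $k$, but no highly transitive action.
\end{cor}

Le Boudec and Matte Bon \cite{LM2} classified the highly transitive actions of certain groups of dynamical origin. Our construction allows one to prescribe the number of such actions.

\begin{cor}\label{c3}
For every cardinal $m\le\aleph_0$, there exists a $2$-generated torsion free infinite simple group with exactly $m$ highly transitive actions up to isomorphism.
\end{cor}

\section{Preliminaries}

\subsection{Conventions and notation}

Groups act on the left. If $X$ is a $G$-set, $G_x$ denotes the stabilizer of $x\in X$ and $\Fix_X(g)$ the set of points fixed by $g\in G$. The set of \emph{periodic points} of $g$ is
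$$\Per_X(g)=\bigcup_{n\ge1}\Fix_X(g^n).$$
We drop the subscript when $X$ is clear. The centralizer of $g$ is denoted by $C(g)$. Subgroups $F_1,\ldots,F_r$ of $G$ form a \emph{malnormal collection} if every non-trivial element of $G$ fixes at most one point of $G/F_1\sqcup\cdots\sqcup G/F_r$.

\begin{lem}[Neumann \cite{Neu}]\label{neu}
Suppose that a group $L$ acts on a set without finite orbits. Then for every finite subset $P$ there is $l\in L$ with $lP\cap P=\emptyset$.
\end{lem}

\subsection{Hyperbolic spaces and groups}

A sequence $(p_n)$ in a metric space, indexed by an interval of $\mathbb Z$, is \emph{$\lambda$-quasi-geodesic} if
$$|n-n'|/\lambda-\lambda\le d(p_n,p_{n'})\le\lambda|n-n'|$$
for all $n,n'$. For the next lemma see \cite[Chapter 3]{CDP} and \cite[Lemma 3.1]{DGO}.

\begin{lem}\label{qg}
For all $\delta\ge0$ and $\lambda\ge1$ there are constants $E,\mu,\kappa$ such that the following hold in every $\delta$-hyperbolic space.
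\begin{enumerate}
\item[(a)] If any $E+1$ or fewer consecutive terms of a sequence form a $\lambda$-quasi-geodesic, then the sequence is $\mu$-quasi-geodesic.
\item[(b)] Two bi-infinite $\mu$-quasi-geodesics at finite Hausdorff distance are at Hausdorff distance less than $\kappa$.
\end{enumerate}
\end{lem}

We use the following standard facts about a torsion free hyperbolic group $G$; see \cite{BH,CDP}. A finitely generated subgroup is quasiconvex if and only if it is undistorted, and it is then hyperbolic. The centralizer of a non-trivial element is infinite cyclic, quasiconvex and malnormal. In particular, $g^n=h^n$ with $n\ne0$ implies $g=h$. A non-cyclic subgroup $L$ is non-elementary, and the attracting fixed points of its elements are dense in its limit set $\partial L\subseteq\partial G$. Finally, every non-trivial element has a positive power that preserves a bi-infinite geodesic in a given Cayley graph of $G$ \cite{Del}.

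\begin{thm}[Kapovich \cite{Kap}]\label{kap}
Every non-cyclic subgroup of a torsion free hyperbolic group $G$ contains a free subgroup of rank $2$ that is malnormal and quasiconvex in $G$.
\end{thm}

The free group of rank $2$ contains malnormal free subgroups of every finite rank (see, e.g., \cite[Theorem 6.14 and Proposition 4.33]{DGO}). So we may replace $2$ by $4$ in Theorem \ref{kap}.

\subsection{Dehn filling and rotating families}\label{sec-rot}

Let $G$ be a torsion free hyperbolic group with a finite generating set $S$, and let $F_1,\ldots,F_r$ be a malnormal collection of quasiconvex subgroups. Then $G$ is hyperbolic relative to this collection \cite[Theorem 7.11]{Bow}. Equivalently, the collection is hyperbolically embedded in $G$ with respect to $S$ \cite[Proposition 4.28]{DGO}. Let $d_S$ and $d_{rel}$ be the word metrics on $G$ with respect to $S$ and $S\cup F_1\cup\cdots\cup F_r$.

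\begin{lem}\label{strong}
Let $H$ be a quasiconvex subgroup of $G$ that intersects all conjugates of all $F_i$ trivially. Then the inclusion of $H$, with a word metric, into $(G,d_{rel})$ is a quasi-isometric embedding.
\end{lem}

\begin{proof}
Being undistorted, $H$ is relatively quasiconvex \cite[Theorem 1.5]{Hru}. Since its parabolic subgroups are trivial, \cite[Theorem 4.19]{Osi06} applies.
\end{proof}

A \emph{filling} is a choice of normal subgroups $N_i\lhd F_i$. We write $N$ for the normal closure of their union in $G$, and $\bar G=G/N$. A statement holds for all \emph{sufficiently deep} fillings if there is a finite subset of $G\setminus\{1\}$ such that it holds whenever all $N_i$ avoid this subset.

\begin{thm}[\cite{Osi07,DGO}]\label{df}
For all sufficiently deep fillings, the natural maps $F_i/N_i\to\bar G$ are injective. If all $F_i/N_i$ are torsion free and hyperbolic, then so is $\bar G$.
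\end{thm}

\begin{proof}
Injectivity and hyperbolicity are \cite[Theorem 1.1 and Corollary 1.2]{Osi07}. By \cite[Theorem 7.19(f)]{DGO}, an element of finite order in $\bar G$ is the image of an element of $G$ with bounded orbits in $(G,d_{rel})$. Since $G$ is torsion free, the latter is conjugate into some $F_i$ by \cite[Corollary 4.20]{Osi06}. So the former is conjugate into $F_i/N_i$.
\end{proof}

The next theorem contains all the geometry of fillings that we need.

\begin{thm}[Dahmani--Guirardel--Osin]\label{rot}
There is $\delta$ such that for every $\rho>0$ there exists a connected graph $\K$, with a $G$-action, that has the following properties.
\begin{enumerate}
\item[(a)] The vertex set of $\K$ contains $G$ equivariantly, and $d_{rel}\le d_\K\le d_S$ on $G$. Each $F_i$ fixes a vertex of $\K$.
\item[(b)] For all sufficiently deep fillings, $\bar\K=\K/N$ is $\delta$-hyperbolic, and the projection $\K\to\bar\K$ is an isometric embedding on every closed ball of radius $\rho$ centered at a point of $G$.
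\end{enumerate}
\end{thm}

\begin{proof}
We take the graph constructed in the proof of \cite[Theorem 6.35]{DGO}. It is obtained from a Cayley graph of $G$ by attaching a combinatorial horoball to each coset of each $F_i$ and coning off the part of the horoball of depth at least $R$, where $R$ is a parameter. An excursion into a horoball joins two elements of one coset, and (a) follows.

By \cite[Lemma 6.45]{DGO}, this graph is $\delta_0$-hyperbolic with $\delta_0\ge1$ independent of $R$. The proof of \cite[Theorem 6.35]{DGO} shows that, for $R>100\delta_0$ and all sufficiently deep fillings, the conjugates of the $N_i$ are the rotation subgroups of an $R$-separated very rotating family. Its apices are at distance more than $R$ from $G$. For $R>2\cdot10^{10}\delta_0$, \cite[Proposition 5.28]{DGO} says that the quotient is $60000\delta_0$-hyperbolic and that balls of radius $R/10$ centered at distance at least $R/5+100\delta_0$ from the apices embed isometrically. It remains to take $R>10\rho$ as well.
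\end{proof}

\section{Quasiconvex actions}

Throughout this section, $G$ is a torsion free hyperbolic group.

\subsection{Subgroups acting freely}

\begin{lem}\label{free}
Let $X$ be a quasiconvex $G$-set and let $L\le G$ be a non-cyclic subgroup without finite orbits in $X$. Then $L$ contains a free subgroup of rank $4$ that acts freely on $X$ and is malnormal and quasiconvex in $G$.
\end{lem}

\begin{proof}
By Theorem \ref{kap} and the remark after it, it suffices to find a non-cyclic subgroup of $L$ acting freely on $X$.

We work in a Cayley graph of $G$. For $x\in X$, let $Z_x$ be the union of all bi-infinite geodesics with both endpoints in $\partial G_x$. Then $Z_{gx}=gZ_x$, and $Z_x$ lies in a bounded neighborhood of $G_x$ by quasiconvexity. A ball meets only finitely many cosets of a given subgroup, and $X$ has finitely many orbits. Hence every ball meets $Z_x$ for only finitely many $x\in X$.

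Fix two distinct points $\xi_1,\xi_2\in\partial L$. By hyperbolicity there is $D_0$ such that, for every $l\in G$, one of the Gromov products $(\xi_1\cdot l)_1$, $(\xi_2\cdot l)_1$ is at most $D_0$. There is also a constant $D$, depending only on $D_0$ and the hyperbolicity constant, with the following property. Suppose that $|l|>D$, $(\xi\cdot l)_1\le D_0$ and $(\eta\cdot 1)_l\le D_0$, where $\xi,\eta\in\partial G$. Then $\xi$ and $\eta$ have disjoint closed neighborhoods $U,V\subseteq\partial G$ such that every geodesic from $U$ to $V$ passes within distance $D$ of both $1$ and $l$.

Let $P$ be the finite set of all $x\in X$ such that $Z_x$ passes within distance $D$ of $1$. Applying Lemma \ref{neu} to the action of $L$ on $X\sqcup G$, we find $l\in L$ with $lP\cap P=\emptyset$ and $|l|>D$. Choose $\xi\in\{\xi_1,\xi_2\}$ and $\eta\in\{l\xi_1,l\xi_2\}$ satisfying the inequalities above, and let $U,V$ be the corresponding neighborhoods.

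Since $\xi,\eta\in\partial L$, there are non-trivial $u,v\in L$ such that both fixed points of $u$ lie in the interior of $U$ and both fixed points of $v$ lie in the interior of $V$. (To get $u$, conjugate a suitable element by a high power of an element with attracting fixed point in the interior of $U$.) After passing to powers, we have
$$u^n(\partial G\setminus U)\subseteq U,\qquad v^n(\partial G\setminus V)\subseteq V$$
for all $n\ne0$. Thus $u$ and $v$ freely generate a free group.

Every non-trivial element of its commutator subgroup is conjugate to an element $w=u^{m_1}v^{n_1}\cdots u^{m_s}v^{n_s}$ with $s\ge1$ and all exponents non-zero. We have $wU\subseteq U$ and $w^{-1}V\subseteq V$, so one fixed point of $w$ in $\partial G$ lies in $U$ and the other in $V$. If $w$ fixed $x\in X$, a geodesic joining these two points would lie in $Z_x$, and we would get $x\in P\cap lP$. Hence the commutator subgroup of $\langle u,v\rangle$ acts freely on $X$.
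\end{proof}

\subsection{Adjoining a free letter}

Let $G'=G*\langle t\rangle$, where $t$ has infinite order. This group is torsion free and hyperbolic. We now extend an action of $G$ to $G'$ in the freest way in which $t$ maps one given tuple to another.

\begin{lem}\label{ext}
Let $X$ be a quasiconvex $G$-set. Let $(x_1,\ldots,x_m)$ and $(y_1,\ldots,y_m)$, $m\ge0$, be tuples of distinct points of $X$ with $y_i\in Gx_i$ for all $i$. Put $P=\{x_1,\ldots,x_m\}$ and $Q=\{y_1,\ldots,y_m\}$. Then $X$ embeds $G$-equivariantly in a quasiconvex $G'$-set $X'$ with the following properties.
\begin{enumerate}
\item[(a)] We have $tx_i=y_i$ for all $i$. Every $G'$-orbit in $X'$ meets $X$ in exactly one $G$-orbit.
\item[(b)] $\Fix_{X'}(g)=\Fix_X(g)$ for every $g\in G\setminus\{1\}$.
\item[(c)] If $\gamma\in G'$ is not conjugate into $G$, then the fixed set of some conjugate of $\gamma$ is contained in $P\cap gP$ or $Q\cap gQ$ for some $g\in G\setminus\{1\}$, or in $P\cap gQ$ for some $g\in G$.
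\item[(d)] Let $x\in X$. For each $i$ with $x_i\in Gx$, choose $a_i,b_i\in G$ with $x_i=a_ix$ and $y_i=b_ix$. Then $G'_x$ is the free product of $G_x$ and the free group with basis consisting of the elements $s_i=b_i^{-1}ta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be the Bass--Serre tree of $G'$ viewed as an HNN-extension of $G$. It has a base vertex $v$ with stabilizer $G$ and an edge $e$ from $v$ to $tv$ with trivial stabilizer. The edges at $v$ are $ge$ and $gt^{-1}e$, for $g\in G$.

Define a graph $Y$ as follows. Its vertices are the classes $[\gamma,x]$ of pairs in $G'\times X$ under the relation $[\gamma g,x]=[\gamma,gx]$, $g\in G$. For each $\gamma\in G'$ and each $i$, an edge $e_{\gamma,i}$ joins $[\gamma,y_i]$ to $[\gamma t,x_i]$. The group $G'$ acts on $Y$, and the rules $[\gamma,x]\mapsto\gamma v$, $e_{\gamma,i}\mapsto\gamma e$ define an equivariant map $Y\to T$.

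The edges over $ge$ are attached to the distinct vertices $[1,gy_i]$, and the edges over $gt^{-1}e$ to the distinct vertices $[1,gx_i]$. So the map is locally injective. Hence it sends every connected component $z$ of $Y$ isomorphically onto a subtree $T_z$ of $T$.

Let $X'$ be the set of components of $Y$. We identify $x\in X$ with the component of $[1,x]$. This is injective, because a component has at most one vertex over $v$. For $z\in X'$ and $g\in G$ we have
\begin{equation}\label{supp}
v\in T_z\iff z\in X,\qquad ge\subseteq T_z\iff z\in gQ,\qquad gt^{-1}e\subseteq T_z\iff z\in gP.
\end{equation}

The edge $e_{1,i}$ shows that $tx_i=y_i$. Since $y_i\in Gx_i$, the map $[\gamma,x]\mapsto Gx$ is constant on components. This proves (a).

A non-trivial element $g\in G$ fixes only the vertex $v$ of $T$, so every $g$-invariant subtree contains $v$. Together with (\ref{supp}), this proves (b).

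If $\gamma$ is not conjugate into $G$, it has an axis in $T$, and this axis lies in $T_z$ for every $z$ fixed by $\gamma$. After conjugation the axis contains two distinct edges at $v$. Now (c) follows from (\ref{supp}) after a further conjugation by an element of $G$.

The group $G'_x$ acts on the component of $[1,x]$, which is a tree. The action is transitive on vertices, with vertex stabilizer $G_x$, and free on edges. There is one orbit of edges for each $i$ with $x_i\in Gx$. It is represented by $e_{b_i^{-1},i}$, which joins $[1,x]$ to $s_i[1,x]$. Bass--Serre theory gives (d).

It remains to show that $G'_x$ is undistorted. Write $h\in G'_x$ in reduced form as
$$h=h_0s_{i_1}^{\pm1}h_1\cdots s_{i_n}^{\pm1}h_n,\qquad h_0,\ldots,h_n\in G_x.$$
This expression describes a reduced path of length $n$ in the component, hence in $T$. So substituting $s_i=b_i^{-1}ta_i$ gives a reduced form $h=g_0t^{\pm1}g_1\cdots t^{\pm1}g_n$ in $G'$. Each $g_l$ is obtained from $h_l$ by multiplying on the left and on the right by elements of a fixed finite set. The length of $h$ in $G'$ is $n+\sum|g_l|$. As $G_x$ is undistorted in $G$, the length of $h_l$ in $G_x$ is at most $c|g_l|+c$ for a constant $c$. Therefore the length of $h$ in $G'_x$ is bounded by a linear function of its length in $G'$.
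\end{proof}

The lemma also provides the peripheral subgroups for our fillings.

\begin{lem}\label{pair}
Let $A,B$ be a malnormal collection of quasiconvex subgroups of $G$ and let $g\in G\setminus BA$. Then
$$F_1=\langle A,t\rangle=A*\langle t\rangle,\qquad F_2=\langle B,gt\rangle=B*\langle gt\rangle$$
form a malnormal collection of quasiconvex subgroups of $G'$. An element of $F_1\cup F_2$ that is conjugate into $G$ is conjugate into $A$ or $B$.
\end{lem}

\begin{proof}
Apply Lemma \ref{ext} to $X=G/A\sqcup G/B$ and the pairs $(x_1,x_2)=(A,B)$ and $(y_1,y_2)=(A,g^{-1}B)$. By (a) and (d), $X'=G'/F_1\sqcup G'/F_2$, and the subgroups $F_1,F_2$ are quasiconvex and have the stated structure. Part (b) gives the last assertion. It also shows that a non-trivial element conjugate into $G$ fixes at most one point of $X'$.

Suppose that some other element fixes two points, and apply (c). The points $x_1,x_2$ lie in different orbits. Hence some $c\in G\setminus\{1\}$ fixes the ordered pair $(x_1,x_2)$ or $(y_1,y_2)$, or some $c\in G$ maps $(y_1,y_2)$ to $(x_1,x_2)$. The first case is impossible because $A\cap B=A\cap g^{-1}Bg=\{1\}$. In the second case $c\in A$ and $cg^{-1}\in B$, so $g\in BA$.
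\end{proof}

\section{Dehn filling}

\subsection{Filling an action}

We use the notation of Section \ref{sec-rot}. Bars denote images modulo $N$.

\begin{thm}\label{fill}
Let $G$ be a torsion free hyperbolic group and $F_1,\ldots,F_r$ a malnormal collection of quasiconvex subgroups. Let $X$ be a quasiconvex $G$-set on which every $F_i$ acts freely. Then the following hold for all sufficiently deep fillings such that the groups $F_i/N_i$ are torsion free and hyperbolic.
\begin{enumerate}
\item[(a)] The group $\bar G$ is torsion free and hyperbolic, and the groups $F_i/N_i$ embed in it.
\item[(b)] The group $N$ acts freely on $X$. The $\bar G$-set $\bar X=X/N$ is quasiconvex, and every $F_i/N_i$ acts freely on it.
\item[(c)] If $h\in G\setminus\{1\}$ fixes a point of $X$, then $\Fix_{\bar X}(\bar h)$ is the image of $\Fix_X(h)$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is Theorem \ref{df}.

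We first represent points of $X$ by subsets of $G$. Choose representatives $x_1,\ldots,x_s$ of the orbits, and a finite generating set for each stabilizer $H_j=G_{x_j}$. For $x=\gamma x_j$ put $O_x=\gamma H_j\subseteq G$. We regard $O_x$ as a copy of the Cayley graph of $H_j$, with metric $d_x$. Left multiplication by $g\in G$ maps $O_x$ isometrically onto $O_{gx}$, and $G_x$ acts simply transitively on the vertices of $O_x$.

The subgroups $H_j$ meet all conjugates of the $F_i$ trivially. By Lemma \ref{strong} and Theorem \ref{rot}(a), there is $\lambda\ge1$, independent of $x$ and $\rho$, such that the vertex sequence of every geodesic of $O_x$ is $\lambda$-quasi-geodesic in $\K$. Let $\delta$ be given by Theorem \ref{rot}, and let $E,\mu,\kappa$ be given by Lemma \ref{qg} for $\delta$ and $\lambda$. Fix
\begin{equation}\label{rho}
\rho>\max\{\lambda E,\ 2\kappa+\lambda+\lambda\mu(2\kappa+\lambda+\mu)\},
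\end{equation}
and consider a filling deep enough for Theorems \ref{df} and \ref{rot}. We write $d$ for the metrics of $\K$ and $\bar\K$.

Balls of radius $\rho$ around points of $G$ embed isometrically in $\bar\K$. This has two consequences. First,
\begin{equation}\label{move}
d(\gamma,n\gamma)>\rho\qquad\text{for all }\gamma\in G,\ n\in N\setminus\{1\}.
\end{equation}
Second, by Lemma \ref{qg}(a), geodesics of $O_x$ project to $\mu$-quasi-geodesics of $\bar\K$. In particular,
\begin{equation}\label{lower}
d(\bar u,\bar w)\ge d_x(u,w)/\mu-\mu\qquad\text{for all }u,w\in O_x.
\end{equation}

Let us prove (b). A non-trivial element of $G_x$ has infinite order, so it has unbounded orbits in $O_x$. By (\ref{lower}), its image in $\bar G$ has unbounded orbits in $\bar\K$. Hence $G_x\cap N=\{1\}$. The stabilizer of $\bar x$ is the image of $G_x$. It is undistorted by (\ref{lower}), since the orbit map $\bar G\to\bar\K$ is Lipschitz. It meets $F_i/N_i$ trivially, since the latter group fixes a point of $\bar\K$.

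Now we prove (c). Let $h\ne1$ fix $x\in X$, and suppose that $\bar h$ fixes $\bar y$ for some $y\in X$. We must find a point of $Ny$ fixed by $h$. There is $h'\in G_y$ with $\bar h'=\bar h$, and $\bar h\ne1$ by (b). Choose $m\ge1$ such that $h^m$ preserves a bi-infinite geodesic $\alpha$ of $O_x$ and $(h')^m$ preserves a bi-infinite geodesic $\alpha'$ of $O_y$. The images of $\alpha$ and $\alpha'$ in $\bar\K$ are $\mu$-quasi-geodesics, and each lies at finite Hausdorff distance from an orbit of $\langle\bar h^m\rangle$. By Lemma \ref{qg}(b), they are at Hausdorff distance less than $\kappa$. Consequently, for each vertex $q$ of $\alpha$ there is $z\in Ny$ with $d(q,O_z)\le\kappa$.

We claim that $z$ is unique and does not depend on $q$. Let $q,q'$ be equal or consecutive vertices of $\alpha$, and suppose that
$$d(q,O_z)\le\kappa,\qquad d(q',O_{nz})\le\kappa$$
for some $n\in N$. Then there are $u,w\in O_z$ with $d(u,nw)\le2\kappa+\lambda$. Hence $d(\bar u,\bar w)\le2\kappa+\lambda$, and (\ref{lower}) gives
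$$d(u,w)\le\lambda\,d_z(u,w)\le\lambda\mu(2\kappa+\lambda+\mu).$$
Therefore $d(w,nw)<\rho$ by (\ref{rho}), and $n=1$ by (\ref{move}). This proves the claim.

Thus there is a unique $z\in Ny$ such that $O_z$ passes within distance $\kappa$ of every vertex of $\alpha$. The element $h^m$ preserves both $Ny$ and $\alpha$, so it fixes $z$. Let $h''\in G_z$ be a preimage of $\bar h$. Then $(h'')^mh^{-m}\in N\cap G_z=\{1\}$. By uniqueness of roots, $h=h''$. So $h$ fixes $z$.
\end{proof}

\subsection{Two kinds of quotients}

\begin{defn}
A pair $(G,X)$ is \emph{admissible} if $G$ is a non-cyclic torsion free hyperbolic group and $X$ is a quasiconvex $G$-set, possibly empty, without finite orbits.

A \emph{quotient} of $(G,X)$ is an admissible pair $(\bar G,\bar X)$ together with an epimorphism $G\to\bar G$ and an equivariant surjection $X\to\bar X$ that induces a bijection between the sets of orbits. We identify these two sets of orbits.

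The quotient \emph{protects} an element $h\in G\setminus\{1\}$ if $\bar h\ne1$, the set $\Per(\bar h)$ is the image of $\Per(h)$, and $C(\bar h)$ is the image of $C(h)$.

Let $b$ assign a positive integer to each orbit. We say that $X$ is \emph{$b$-bounded} if every non-trivial element of $G$ has fixed points in at most one orbit $O$, and has at most $b(O)$ of them.
\end{defn}

Any finite set of periodic points of $g$ is fixed by a positive power of $g$. So in a $b$-bounded $G$-set, the same restrictions hold for the periodic points of non-trivial elements.

\begin{prop}\label{absorb}
Let $(G,X)$ be admissible and $b$-bounded. Let $L\le G$ be a non-cyclic subgroup without finite orbits in $X$, let $g\in G$, and let $\Omega\subseteq G\setminus\{1\}$ be finite. Then $(G,X)$ has a $b$-bounded quotient that protects all elements of $\Omega$ and in which $\bar g\in\bar L$.
\end{prop}

\begin{proof}
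We may assume that $g\notin L$. Put
$$X^+=X\sqcup\bigsqcup_{h\in\Omega}G/C(h).$$
This is a quasiconvex $G$-set. Since $L$ is not virtually cyclic, it has no finite orbits in $X^+$. By Lemma \ref{free}, $L$ contains a malnormal quasiconvex subgroup $A*B$ of $G$ that acts freely on $X^+$, where $A$ and $B$ are free of rank $2$. Then $A,B$ is a malnormal collection in $G$, and $g\notin BA$.

Let $G'=G*\langle t\rangle$, and let $F_1=A*\langle t\rangle$ and $F_2=B*\langle gt\rangle$ be as in Lemma \ref{pair}. Let $X'\supseteq X^+$ be the $G'$-set given by Lemma \ref{ext} with $m=0$. Suppose that a non-trivial element of $F_1\cup F_2$ fixes a point of $X'$. It is conjugate into $G$ by Lemma \ref{ext}(c), and hence into $A$ or $B$ by Lemma \ref{pair}. This contradicts Lemma \ref{ext}(b). Thus $F_1$ and $F_2$ act freely on $X'$.

We choose the filling as follows. Let $a_1,a_2$ be a basis of $A$ and let
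$$w_1=a_1a_2^{\,p+1}a_1a_2^{\,p+2}\cdots a_1a_2^{\,2p}.$$
Let $w_2$ be the same word in a basis of $B$. Define $N_1\lhd F_1$ as the normal closure of $t^{-1}w_1$, and $N_2\lhd F_2$ as the normal closure of $(gt)^{-1}w_2$. Then $F_1/N_1\cong A$ and $F_2/N_2\cong B$. For large $p$ these relators satisfy the $C'(1/6)$ condition in the free groups $F_1$ and $F_2$. By Greendlinger's lemma \cite[Chapter V]{LS}, the filling avoids any given finite set of non-trivial elements once $p$ is large enough. We fix $p$ so that Theorem \ref{fill} applies to $G'$ and $X'$.

Let $N$ be the kernel of the filling and $\bar G=G'/N$. In $\bar G$ we have $\bar t=\bar w_1$ and $\bar g=\bar w_2\bar w_1^{-1}$. Hence $G\to\bar G$ is onto and $\bar g\in\bar L$. By Lemma \ref{ext}(a), the map $X^+\to X'/N$ is onto and induces a bijection between the sets of orbits. Let $\bar X$ be the image of $X$. By Theorem \ref{fill}(a),(b), the group $\bar G$ is torsion free and hyperbolic, $\bar X$ is quasiconvex, and the free group $F_1/N_1$ of rank $2$ embeds in $\bar G$ and acts freely on $\bar X$. So $(\bar G,\bar X)$ is a quotient of $(G,X)$.

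Theorem \ref{fill}(b),(c) and Lemma \ref{ext}(b) give the following.
\begin{itemize}
\item[($*$)] If $h\in G\setminus\{1\}$ fixes a point of $X^+$, then $\bar h\ne1$, and the fixed set of $\bar h$ in $X'/N$ is the image of $\Fix_{X^+}(h)$.
\end{itemize}
For $x\in X$, the stabilizer of $\bar x$ is the image of $G'_x$, and $G'_x=G_x$ by Lemma \ref{ext}(d). So every non-trivial element of $\bar G$ with a fixed point in $\bar X$ has a preimage to which ($*$) applies. Hence $\bar X$ is $b$-bounded.

Finally, let $h\in\Omega$. All powers of $h$ fix the base point $\omega$ of $G/C(h)$. By ($*$), $\bar h\ne1$ and $\Per_{\bar X}(\bar h)$ is the image of $\Per_X(h)$. Since $C(h)$ is malnormal, $\omega$ is the only fixed point of $h$ in its orbit. By ($*$) again, $\bar\omega$ is the only fixed point of $\bar h$ in its orbit. Therefore $C(\bar h)$ fixes $\bar\omega$, and so it is the image of $C(h)$.
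\end{proof}

\begin{prop}\label{trans}
Let $(G,X)$ be admissible and $b$-bounded, and let $\Omega\subseteq G\setminus\{1\}$ be finite. Let $(x_1,\ldots,x_m)$ and $(y_1,\ldots,y_m)$ be tuples of distinct points of one orbit $O$, where $m\le b(O)$. Then $(G,X)$ has a $b$-bounded quotient that protects all elements of $\Omega$ and in which some group element maps $\bar x_i$ to $\bar y_i$ for all $i$.
\end{prop}

\begin{proof}
Let $(G',X')$ be given by Lemma \ref{ext}. By part (b) of that lemma, $G$ acts freely on $X'\setminus X$. So $G$ has no finite orbits in $X'$, and $(G',X')$ is admissible.

An element that is not conjugate into $G$ fixes at most $m$ points, all in the orbit containing $O$, by part (c). Together with (b), this shows that $X'$ is $b$-bounded. Non-trivial elements of $G$ have the same periodic points in $X'$ as in $X$, and the same centralizers in $G'$ as in $G$.

Apply Proposition \ref{absorb} to $(G',X')$ with $L=G$, $g=t$ and the set $\Omega$. In the resulting pair, $\bar t$ lies in the image of $G$. Hence $G\to\bar G$ is onto, and so is $X\to\bar X$. This pair is the required quotient of $(G,X)$, since $\bar t\bar x_i=\bar y_i$.
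\end{proof}

\section{The limit construction}

\begin{thm}\label{limit}
Let $\Gamma$ be a non-cyclic torsion free hyperbolic group and $\Omega\subseteq\Gamma\setminus\{1\}$ a finite set. Let $J$ be a countable set and let $k_j\in\{2,3,\ldots,\infty\}$ for $j\in J$. Then there exist a quotient $G$ of $\Gamma$ and a $G$-set $X=\bigsqcup_{j\in J}X_j$ with the following properties.
\begin{enumerate}
\item[(a)] The group $G$ is torsion free and non-abelian, and centralizers of non-trivial elements are cyclic.
\item[(b)] Each $X_j$ is infinite, and $G$ acts on it $k_j$-transitively.
\item[(c)] For every $g\in G\setminus\{1\}$, the set $\Per(g)$ is finite. If it is non-empty, it lies in a single $X_j$ and has at most $k_j$ elements.
\item[(d)] Every proper subgroup of $G$ is cyclic or has a finite orbit in $X$.
\item[(e)] The images of the elements of $\Omega$ are non-trivial and have no periodic points.
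\end{enumerate}
There are $2^{\aleph_0}$ pairwise non-isomorphic groups $G$ with these properties.
\end{thm}

\begin{proof}
Identify $J$ with a set of positive integers and enumerate the elements of $\Gamma$ as $\gamma_1,\gamma_2,\ldots$. We consider two kinds of \emph{tasks}.
\begin{itemize}
\item A task of type I consists of an index $j\in J$, an integer $m\le k_j$, and two $m$-tuples $(u_l)$, $(v_l)$ of elements of $\Gamma$.
\item A task of type II consists of a finitely generated subgroup $L\le\Gamma$ and an element $g\in\Gamma$.
\end{itemize}
There are countably many tasks. We list them in a sequence in which each occurs infinitely often.

\medskip\noindent\emph{The construction.}
We construct admissible pairs $(G_i,X^i)$ and finite sets $\Omega_i\subseteq G_i\setminus\{1\}$, where each $G_i$ is a quotient of $G_{i-1}$. The orbits of $X^i$ are indexed by the elements $j\le i$ of $J$, and the $j$-th orbit has a base point $o_j$. The set $X^i$ is $b_i$-bounded for a function $b_i$ whose value on the $j$-th orbit is at most $k_j$. We start with $G_0=\Gamma$, $X^0=\emptyset$ and $\Omega_0=\Omega$.

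At step $i$ we do the following to $(G_{i-1},X^{i-1})$. If $i\in J$, we add a free orbit with a base point $o_i$ and assign to it the bound $1$. If the image of $\gamma_i$ is non-trivial, we add it to $\Omega_{i-1}$. Then we look at the $i$-th task.

Suppose it has type I, that $j\le i$, and that each of the tuples $(u_lo_j)$ and $(v_lo_j)$ consists of distinct points. We raise the bound on the $j$-th orbit to $m$ if it is smaller, and apply Proposition \ref{trans} to these tuples. Suppose instead that it has type II and that the image of $L$ is non-cyclic and has no finite orbits. Then we apply Proposition \ref{absorb} to the images of $L$ and $g$. In all other cases we pass to the identity quotient.

In either application we protect the current finite set, and $\Omega_i$ is its image. This defines $(G_i,X^i)$.

Let $G$ be the direct limit of the groups $G_i$, and $X=\bigsqcup X_j$ the direct limit of the sets $X^i$. Any finite collection of equalities between elements of $G$, or between points of $X$, already holds at some finite stage.

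\medskip\noindent\emph{Parts (a), (c) and (e).}
The groups $G_i$ are torsion free and non-abelian and $\Gamma$ is finitely generated. So $G$ is torsion free and non-abelian.

Let $g\in G\setminus\{1\}$. It is the image of an element $g_i\in\Omega_i$ for some $i$, and it is protected at all later steps. Adding free orbits does not create periodic points. Hence $C(g)$ is the image of the cyclic group $C(g_i)$, and $\Per(g)$ is the image of $\Per(g_i)$. This proves (a), and (c) follows because $X^i$ is $b_i$-bounded. The same argument with $i=0$ gives (e).

\medskip\noindent\emph{Part (b).}
Suppose that $X_j$ is finite. The action of a finite generating set of $\Gamma$ on $X_j$ is described by finitely many equalities. So some $X^i$ has a finite orbit, which contradicts admissibility.

Consider two $m$-tuples of distinct points of $X_j$, where $m\le k_j$ is finite. They have the form $(u_lo_j)$ and $(v_lo_j)$, and these tuples consist of distinct points at every stage $i\ge j$. The corresponding task is therefore carried out at some step. So some element of $G$ maps the first tuple to the second.

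\medskip\noindent\emph{Part (d).}
First let $L\le\Gamma$ be finitely generated, and suppose that its image in $G$ is non-cyclic and has no finite orbits in $X$. Then the same is true at every finite stage. All tasks $(L,g)$ are therefore carried out, and $L$ maps onto $G$. This proves (d) for finitely generated subgroups.

Now let $M\le G$ be any non-cyclic subgroup without finite orbits. By (a) it contains non-commuting elements $g$ and $h$. For each point $x$ of the finite set $\Per(g)$, choose finitely many elements of $M$ that move $x$ to more than $|\Per(g)|$ distinct points. Let $M_0$ be generated by $g$, $h$ and all the chosen elements. A finite orbit of $M_0$ would be contained in $\Per(g)$, which our choice rules out. Hence $M_0=G$, and so $M=G$.

\medskip\noindent\emph{The number of groups.}
We insert a binary choice after each step. By Lemma \ref{free}, the group $G_i$ has a proper non-cyclic subgroup $L$ acting freely on $X^i$. Take $g\in G_i\setminus L$. Proposition \ref{absorb} gives a quotient protecting $\Omega_i$ in which $\bar g\in\bar L$. Its kernel contains a non-trivial element $z$. We either pass to this quotient, or keep $(G_i,X^i)$ and add $z$ to $\Omega_i$.

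Neither option affects the arguments above. The element $z$ dies in $G$ in the first case and survives in the second. Different sequences of choices thus give different kernels in $\Gamma$. There are only countably many homomorphisms from $\Gamma$ to a given countable group, so we obtain $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\section{Applications}

In this section $G$ and $X$ are given by Theorem \ref{limit} for some non-empty $\Omega$. The next result completes the proof of Theorem \ref{main}.

\begin{thm}\label{class}
The group $G$ is infinite, simple and $2$-generated. If $k_j<\infty$, the action on $X_j$ is not $(k_j+1)$-transitive. Every $2$-transitive action of $G$ is isomorphic to the action on $X_j$ for exactly one $j\in J$.
\end{thm}

\begin{proof}
We refer to the parts of Theorem \ref{limit}. By (a), $G$ is infinite. By (e), it has a non-trivial element $g$ without periodic points. For any $h\notin C(g)$, the subgroup $\langle g,h\rangle$ is non-cyclic and has no finite orbits. By (d) it equals $G$.

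Let $M$ be a non-trivial normal subgroup. If $M$ has a finite orbit in $X_j$, then by normality all its orbits in $X_j$ are finite. This contradicts (b) and (c). If $M=\langle g\rangle$ is cyclic, then $C(g)$ has index at most $2$ in $G$. So $G$ is torsion free and virtually cyclic, hence cyclic, which contradicts (a). Thus $M=G$ by (d).

Suppose that $k_j<\infty$ and that the action on $X_j$ is $(k_j+1)$-transitive. Choose $k_j+1$ points and an element $g$ that swaps two of them and fixes the others. Then $g$ is non-trivial and has $k_j+1$ periodic points, contrary to (c).

Now let $G$ act $2$-transitively on a set $Y$, and let $M$ be the stabilizer of $y\in Y$. The action is faithful since $G$ is simple, and $M$ is a maximal subgroup. If $M$ is cyclic, then it acts freely on $Y\setminus\{y\}$, as every faithful transitive action of an abelian group is free. An element swapping two points of $Y$ then has order $2$, which contradicts (a).

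By (d), $M$ therefore has a finite orbit $P$ in some $X_j$. Being maximal, $M$ is the setwise stabilizer of $P$. So $Y$ is isomorphic to the set of $G$-translates of $P$. Suppose that $|P|\ge2$. By Lemma \ref{neu}, some translate of $P$ is disjoint from $P$. Since $X_j$ is infinite and $2$-transitive, some other translate meets $P$ without being equal to it. This contradicts $2$-transitivity on $Y$. Hence $|P|=1$ and $Y\cong X_j$.

Finally, a point stabilizer of $X_j$ is non-trivial, and by (c) it fixes no point of $X_{j'}$ for $j'\ne j$. So the $G$-sets $X_j$ are pairwise non-isomorphic.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c1}--\ref{c3}]
By Theorem \ref{main},
$$\td(G)=\sup\bigl(\{1\}\cup\{k_j\mid j\in J\}\bigr),$$
and the highly transitive actions of $G$ are exactly the $X_j$ with $k_j=\infty$.

For Corollary \ref{c1}, let $\Gamma$ be a torsion free cocompact lattice in $\mathrm{Sp}(2,1)$. It is hyperbolic and has property (T), which passes to quotients. Take $J=\emptyset$ if $k=1$, and a single index with $k_j=k$ otherwise. For Corollary \ref{c2}, take $J=\{2,3,\ldots\}$ and $k_j=j$. For Corollary \ref{c3}, take $|J|=m$ and $k_j=\infty$ for all $j$.
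\end{proof}

We conclude by listing the maximal subgroups of $G$, or equivalently its primitive actions.

\begin{prop}\label{max}
The maximal subgroups of $G$ are exactly the following:
\begin{enumerate}
\item[(a)] the setwise stabilizers of non-empty finite subsets $P\subseteq X_j$ with $|P|\le k_j$;
\item[(b)] the maximal cyclic subgroups that have no finite orbits in $X$.
\end{enumerate}
\end{prop}

\begin{proof}
A maximal subgroup $M$ is non-trivial. If it has a finite orbit $P\subseteq X_j$, it is the stabilizer of $P$, and $|P|\le k_j$ by Theorem \ref{limit}(c). Otherwise it is as in (b), by Theorem \ref{limit}(d). Conversely, the subgroups in (b) are maximal by Theorem \ref{limit}(d).

Let $M$ be the stabilizer of a set $P$ as in (a). It is non-trivial and acts transitively on $P$. We claim that $P$ is its only finite orbit. By Theorem \ref{limit}(c), all its finite orbits lie in $X_j$. If $|P|<k_j$, then $M$ is transitive on the infinite set $X_j\setminus P$. If $|P|=k_j$, then $\Per(g)=P$ for all $g\in M\setminus\{1\}$. The claim follows.

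Let $M'$ be a proper subgroup of $G$ containing $M$. Then $M'$ has a finite orbit. Indeed, this follows from Theorem \ref{limit}(d) if $M'$ is not cyclic, and otherwise $M$ has finite index in $M'$. This orbit is a union of finite $M$-orbits, so it equals $P$. Thus $M'=M$.
\end{proof}

\section{Some open problems}

Our groups are not finitely presented. Otherwise the sequence $(G_i)$ would stabilize, and an infinite hyperbolic group cannot be simple. The method gives no information on the following question.

\begin{prob}
Does there exist an infinite finitely presented group $G$ with $3<\td(G)<\infty$?
\end{prob}

In a $k$-transitive group, the setwise stabilizer of $k$ points maps onto the symmetric group of degree $k$. Hence every group of finite exponent has finite transitivity degree. A positive answer to the next question would give a very different solution to Problem \ref{p1}.

\begin{prob}
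Does there exist, for every $k$, an infinite $k$-transitive permutation group of finite exponent?
\end{prob}

Finally, the examples in Corollary \ref{c1} are infinite and have property (T), so they are not amenable.

\begin{prob}
Which integers are transitivity degrees of infinite amenable groups?
\end{prob}

\end{document}
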